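# $\kappa$-Madness and Singular Cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assume GCH and let $\kappa$ be supercompact. For every cardinal $\lambda\geq\kappa^{++}$ we construct a model in which $\kappa$ is still supercompact and the least size of a $\kappa$-mad family is exactly $\lambda$. In particular, $\mathfrak a_\kappa$ can be singular, even of countable cofinality.

## Introduction

A mad family may be simple in two senses: it may have a simple definition, or it may have few members. For uncountable $\kappa$, the first sense was studied by Horowitz and Shelah. Starting from a supercompact cardinal, they obtained a model with no $\Sigma^1_1(\kappa)$ $\kappa$-mad families ([HwSh1]), and later a model of $ZF+DC_\kappa$ with no $\kappa$-mad families at all ([HwSh2]). Here we take their ultrafilter argument as the starting point for a study of the second sense.

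**Definition 1:** Let $\kappa$ be regular and uncountable.

a. A family $\mathcal A\subseteq[\kappa]^\kappa$ is *$\kappa$-mad* if $|\mathcal A|\geq\kappa$, distinct members of $\mathcal A$ have bounded intersection, and every set in $[\kappa]^\kappa$ has unbounded intersection with some member of $\mathcal A$. The least size of such a family is $\mathfrak a_\kappa$.

b. For $f,g\in\kappa^\kappa$, write $f\leq^*g$ if $f(\beta)\leq g(\beta)$ for all large enough $\beta<\kappa$. The least sizes of an unbounded and of a cofinal subset of $(\kappa^\kappa,\leq^*)$ are $\mathfrak b_\kappa$ and $\mathfrak d_\kappa$.

On $\omega$, Shelah proved that $\mathfrak b<\mathfrak a$ is consistent ([Sh1]) and that $\mathfrak a$ can be singular of uncountable cofinality ([Sh2]). Brendle then showed that $\mathfrak a$ can be $\aleph_\omega$ ([Br]). The last two results use iterations of dominating reals along ill-founded orders. This method has no direct higher analog, since eventual strict domination on $\kappa^\kappa$ is well-founded.

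For uncountable $\kappa$, the cardinal $\mathfrak b_\kappa$ is regular and $\kappa^+\leq\mathfrak b_\kappa\leq\mathfrak a_\kappa$. Improving a theorem of Blass, Hyttinen and Zhang ([BHZ]), Raghavan and Shelah proved that $\mathfrak b_\kappa=\kappa^+$ implies $\mathfrak a_\kappa=\kappa^+$ ([RaSh]). They asked whether the same holds for $\kappa^{++}$ (Question 14 there). Problem 4.1 of [FiSo] asks whether $\mathfrak b_\kappa$ and $\mathfrak a_\kappa$ can differ at all, which they must if $\mathfrak a_\kappa$ is singular. We prove the higher analog of the theorems of Shelah and Brendle on singular values, and this also answers both questions. The following is a consequence of Theorem 20.

**Main result:** Suppose that $\kappa$ is a Laver-indestructible supercompact cardinal and that GCH holds from $\kappa$ on. Let $\kappa^{++}\leq\mu\leq\lambda\leq\chi$ be cardinals, where $\mu$ and $\chi$ are regular and $\mu$ is not the successor of a cardinal of cofinality $\leq\kappa$. Then in a cofinality preserving extension, $\kappa$ is supercompact and
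$$\mathfrak b_\kappa=\mu,\qquad \mathfrak a_\kappa=\lambda,\qquad \mathfrak d_\kappa=2^\kappa=\chi.$$

Nothing is assumed about the cofinality of $\lambda$. For example, we may have $\mathfrak b_\kappa=\kappa^{++}$ and $\mathfrak a_\kappa=\kappa^{+\omega}$. Apart from the excluded values of $\mu$, the ZFC restrictions quoted above are therefore the only ones on the pair $(\mathfrak b_\kappa,\mathfrak a_\kappa)$ at a supercompact cardinal.

We first add an almost disjoint family of size $\lambda$ in the manner of Hechler ([He]). We then iterate Mathias type forcings that destroy all smaller $\kappa$-mad families, while the generic family stays maximal. As in [Br] and [BrFi], its maximality is witnessed by members whose indices lie outside a small submodel.

The forcing that destroys a family $\mathcal A$ is built from a *Luzin sequence* of $\kappa^+$ members of $\mathcal A$. This is a strong form of Luzin's inseparability (see [AbSh], and [DoSh] for inseparable subfamilies of mad families under PFA), defined relative to the generic family. We show that every $\kappa$-mad family of size $<\lambda$ in the final model contains such a sequence. The ultrafilter used for this, and the idea that a member of $\mathcal A$ which meets a pseudo-intersection gives rise to sets in the ultrafilter, come from Claim 9 of [HwSh1]. The main new ingredient is the analysis of the iteration over a small submodel in Claims 12, 15 and 16.

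## Proof of the main result

In forcing, $p\leq q$ means that $q$ is stronger. A set is *small* if it has size $<\kappa$. For subsets of $\kappa$, the relations $\subseteq^*$ and $=^*$, and almost disjointness, are taken modulo bounded sets. A family has the *intersection property* if each of its small subfamilies has unbounded intersection. A *pseudo-intersection* of a family is an unbounded set that is almost contained in all of its members.

**Hypothesis 2:** a. $\kappa$ is measurable, and remains so in every $(<\kappa)$-directed closed extension.

b. $\mu>\kappa^+$ is regular, and $\nu^\kappa<\mu$ for all $\nu<\mu$.

c. $\lambda\geq\mu$ is a cardinal, $\chi\geq\lambda$ is regular, and $\chi^{<\mu}=\chi$. We let $\Lambda$ be the ordinal sum $\lambda+\chi$.

**Definition 3:** A *stem* is a pair $(u,h)$ with $u\subseteq h<\kappa$, and $h$ is its *height*. The stem $(u',h')$ *extends* $(u,h)$ if $h\leq h'$ and $u'\cap h=u$.

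We define $\mathbb P_\eta$ by induction on $\eta\in[\lambda,\Lambda]$. At each $\varepsilon\in[\lambda,\Lambda)$ we use a set $\mathcal B_\varepsilon$ of nice $\mathbb P_\varepsilon$-names for subsets of $\kappa$ that is forced to have the intersection property. These sets are chosen in Definition 6.

A. A condition $p\in\mathbb P_\eta$ consists of:

1. A small set $dom(p)\subseteq\eta$, and a stem $(u^p_\varepsilon,h^p_\varepsilon)$ for each $\varepsilon\in dom(p)$.
2. A small set $\Pi^p$ of triples $(\zeta,\xi,\gamma)$ such that $\zeta\neq\xi$ are in $dom(p)\cap\lambda$, $\gamma<\kappa$, and $u^p_\zeta\cap u^p_\xi\subseteq\gamma$.
3. A small set $\Phi^p_\varepsilon\subseteq\mathcal B_\varepsilon$ for each $\varepsilon\in dom(p)\setminus\lambda$.

B. $p\leq q$ iff:

1. $dom(p)\subseteq dom(q)$, the stems of $q$ extend those of $p$, and $\Pi^p\subseteq\Pi^q$.
2. For $\varepsilon\in dom(p)\setminus\lambda$ we have $\Phi^p_\varepsilon\subseteq\Phi^q_\varepsilon$, and $q\restriction\varepsilon\Vdash u^q_\varepsilon\setminus h^p_\varepsilon\subseteq\dot B$ for every $\dot B\in\Phi^p_\varepsilon$.

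C. The *trunk* of $p$ is the function $(u^p_\varepsilon:\varepsilon\in dom(p))$. Let $\mathbb P=\mathbb P_\Lambda$. For a generic $G\subseteq\mathbb P$, let $G_\eta=G\cap\mathbb P_\eta$ and $X_\varepsilon=\bigcup\{u^p_\varepsilon:p\in G\}$. For $\xi<\lambda$ we write $a_\xi$ for $X_\xi$, and for small $F\subseteq\lambda$ we let $a_F=\bigcup_{\xi\in F}a_\xi$.

**Observation 4:** a. If $\lambda\leq\varepsilon\leq\eta$, $p\in\mathbb P_\eta$ and $p\restriction\varepsilon\leq r\in\mathbb P_\varepsilon$, then replacing $p\restriction\varepsilon$ by $r$ gives a condition above $p$. Hence $\mathbb P_\varepsilon$ is a complete subforcing of $\mathbb P_\eta$.

b. Raising the heights of stems, without changing the trunk, gives a stronger condition.

c. $\mathbb P_\eta$ is $(<\kappa)$-directed closed and $\kappa^+$-c.c.

d. Each $X_\varepsilon$ is unbounded, and the sets $a_\xi$ are pairwise almost disjoint.

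e. If $p\in G$ and $\dot B\in\Phi^p_\varepsilon$, then $X_\varepsilon\setminus h^p_\varepsilon\subseteq\dot B[G]$. Hence $X_\varepsilon\subseteq^*\dot B[G]$ for all $\dot B\in\mathcal B_\varepsilon$.

**Proof:** Clauses (a), (b) and (e) are immediate. Given a small set of conditions, take the unions of all their components and the suprema of the heights. This is an upper bound if the set is directed, by induction on the coordinates. It is also an upper bound if the trunks are pairwise compatible functions, since then no stem gains a point. As $\kappa^{<\kappa}=\kappa$, the $\Delta$-system lemma gives the chain condition.

For (d), a point above all the heights in $p$ can be added to $u^p_\xi$ when $\xi<\lambda$. When $\varepsilon\geq\lambda$, first extend $p\restriction\varepsilon$ to force some large point into all members of $\Phi^p_\varepsilon$. Finally, for distinct $\zeta,\xi\in dom(p)\cap\lambda$, a triple $(\zeta,\xi,\gamma)$ with $\gamma$ large can be added to $\Pi^p$. $\square$

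In particular, no new small sequences are added, and $\kappa$ is inaccessible in all the models below.

**Definition 5:** Work in $V[G_\eta]$.

a. $\mathcal J$ is the family of all $A\subseteq\kappa$ such that $A=^*a_F$ for some small $F\subseteq\lambda$. This $F$ is unique, and we denote it by $F(A)$. Two sets $A,A'\in\mathcal J$ are almost disjoint iff $F(A)\cap F(A')=\emptyset$.

b. Let $S\subseteq\kappa^+$ be unbounded. A set $e\subseteq\kappa$ is *free* for a sequence $(A_\alpha:\alpha\in S)$ if $e\cap A_\alpha=\emptyset$ for unboundedly many $\alpha\in S$.

c. A *test* is a pair $T=(\rho,(A_\alpha:\alpha\in S))$, where $\rho<\kappa$ is an infinite cardinal, $S\subseteq\kappa^+$ is unbounded, and the $A_\alpha$ are pairwise almost disjoint members of $\mathcal J$. They are allowed to be bounded.

d. Let $\bar b=(b_\alpha:\alpha<\kappa^+)$ be a sequence of subsets of $\kappa$, and let $T$ be a test. Then $B(\bar b,T)$ is the set of all $x<\kappa$ such that for every free $e\in[\kappa]^{\leq\rho}$ there is $\alpha\in S$ with $x\in b_\alpha$ and $e\cap A_\alpha=\emptyset$.

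e. A set is *thick* for $\bar b$ if it includes $B(\bar b,T)$ for some test $T$. The sequence $\bar b$ is *Luzin* if its thick sets have the intersection property.

If all the $A_\alpha$ are empty, then $B(\bar b,T)=\bigcup_{\alpha\in S}b_\alpha$. These tests suffice for destroying mad families. The other tests serve to protect the generic family. Note that the constant sequence with value $\kappa$ is Luzin.

**Definition 6:** Every $\varepsilon\in[\lambda,\Lambda)$ is of one of two kinds.

- If $\varepsilon$ is *short*, then $|\mathcal B_\varepsilon|<\mu$.
- If $\varepsilon$ is *Luzin*, we fix a sequence $\dot b^\varepsilon=(\dot b^\varepsilon_\alpha:\alpha<\kappa^+)$ of nice $\mathbb P_\varepsilon$-names that is forced to be Luzin. Then $\mathcal B_\varepsilon$ is the set of all nice $\mathbb P_\varepsilon$-names that are forced to be thick for it.

We require the following for every $\eta\in[\lambda,\Lambda)$.

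a. Every set of fewer than $\mu$ nice $\mathbb P_\eta$-names that is forced to have the intersection property equals $\mathcal B_\varepsilon$ for some short $\varepsilon\geq\eta$.

b. For every $\kappa^+$-sequence $\dot b$ of nice $\mathbb P_\eta$-names there is a Luzin $\varepsilon\geq\eta$ such that $\dot b^\varepsilon$ names $\dot b$ if $\dot b$ is Luzin in $V[G_\varepsilon]$, and names the constant sequence $\kappa$ otherwise.

By induction $|\mathbb P_\eta|\leq\chi$. Since $\chi^{<\mu}=\chi$, the usual bookkeeping achieves (a) and (b).

**Observation 7:** The following hold in $V[G]$.

a. $\mathfrak d_\kappa=2^\kappa=\chi$.

b. Every family of fewer than $\mu$ sets with the intersection property has a pseudo-intersection. Hence $\mathfrak b_\kappa\geq\mu$.

c. No $\kappa$-mad family of size $<\chi$ contains a Luzin sequence of distinct sets.

**Proof:** By the chain condition, every sequence of fewer than $\chi$ subsets of $\kappa$ belongs to some $V[G_\eta]$ with $\eta<\Lambda$.

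a. Counting nice names gives $2^\kappa\leq\chi$. By 4(a) and 4(b), no function in $V[G_\eta]$ eventually dominates $\beta\mapsto\min(X_\eta\setminus\beta)$. So $\mathfrak d_\kappa\geq\chi$.

b. The first statement follows from 6(a) and 4(e). Given fewer than $\mu$ functions, let $X$ be a pseudo-intersection of their clubs of closure points. Then $\beta\mapsto\min(X\setminus(\beta+1))$ eventually dominates all of them.

c. Let $\mathcal A$ be almost disjoint of size $<\chi$, and let $\bar b$ be a Luzin sequence of distinct members of $\mathcal A$. Being Luzin is downward absolute. So there is a Luzin $\varepsilon$ with $\dot b^\varepsilon[G]=\bar b$ and $\mathcal A\in V[G_\varepsilon]$. For $a\in\mathcal A$ there is $\gamma<\kappa$ such that $b_\alpha\cap a\subseteq\gamma$ for unboundedly many $\alpha$. Then $\gamma\cup(\kappa\setminus a)$ is thick in $V[G_\varepsilon]$, so $X_\varepsilon\cap a$ is bounded. Thus $\mathcal A$ is not maximal. $\square$

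The next fact is combinatorial and holds in all our models. We use it together with the remark that a set of size $\leq\rho$ meets at most $\rho$ members of a disjoint family.

**Observation 8:** Let $(A_\alpha:\alpha\in S)$ be subsets of $\kappa$, where $S\subseteq\kappa^+$ is unbounded. Let $\rho<\kappa$ be an infinite cardinal and let $d:S\times S\to\kappa$. Then there is $\sigma<\kappa$ such that for every $\beta<\kappa^+$ there is a small $c\subseteq S\setminus\beta$ satisfying:

a. $d(\alpha,\alpha')\leq\sigma$ for all $\alpha,\alpha'\in c$.

b. Every free $e\in[\sigma]^{\leq\rho}$ is disjoint from $A_\alpha$ for more than $\rho$ many $\alpha\in c$.

**Proof:** Fix $\beta$. For $i<\rho^+$ choose increasing ordinals $\sigma_i<\kappa$ and increasing small sets $c_i\subseteq S\setminus\beta$ as follows. For each free $e\in[\sigma_i]^{\leq\rho}$, put into $c_i$ some $\rho^+$ many $\alpha$ with $e\cap A_\alpha=\emptyset$. Let $\sigma_{i+1}$ bound $d$ on $c_i\times c_i$. Then $\sigma=\sup_i\sigma_i$ and $c=\bigcup_ic_i$ work for $\beta$. A single value of $\sigma$ occurs for unboundedly many $\beta$. $\square$

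We now study the iteration over small submodels. Fix a large enough regular cardinal $\Theta$.

**Definition 9:** A model $N\prec(H(\Theta),\in)$ in $V$ is *good* if it contains the iteration and its parameters, $|N|<\mu$, $N^\kappa\subseteq N$, and $N\cap\mu$ is an ordinal. For $\eta\in N\cap[\lambda,\Lambda]$, let $H_\eta=G_\eta\cap N$, and let $H=H_\Lambda$.

Let $I_N$ be the family of all sets $\gamma\cup a_F$ with $\gamma<\kappa$ and $F\subseteq\lambda\cap N$ small. A *test of $V[H_\eta]$* is a test in $V[H_\eta]$ such that $F(A_\alpha)\subseteq N$ for all $\alpha$.

**Observation 10:** a. Every subset of $H(\Theta)$ of size $<\mu$ is included in a good model. The union of an increasing $\kappa^+$-chain of good models is good.

b. If $N$ is good, then $\kappa^+\subseteq N$, and $\mathcal B_\varepsilon\subseteq N$ for every short $\varepsilon\in N$.

c. If $N$ is good and $\eta\in N$, then $\mathbb P_\eta\cap N$ is a complete subforcing of $\mathbb P_\eta$. The nice $(\mathbb P_\eta\cap N)$-names for subsets of $\kappa$ are exactly the nice $\mathbb P_\eta$-names for subsets of $\kappa$ that belong to $N$.

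d. Every family of fewer than $\mu$ subsets of $\kappa$ in $V[G]$ is included in $V[H]$ for some good $N$.

**Proof:** Clause (a) follows from 2(b) by closing off in $\kappa^+$ steps, and (b) is clear. For (c), an antichain of $\mathbb P_\eta\cap N$ is an antichain of $\mathbb P_\eta$, so it has size $\leq\kappa$ and belongs to $N$. Now use elementarity. Clause (d) follows from (a) and the chain condition. $\square$

Until the end of Claim 16, we fix a good $N$, an index $\xi^*\in\lambda\setminus N$, and an infinite cardinal $\rho^*<\kappa$. For $p\in\mathbb P$, let
$$out(p)=(u^p_\varepsilon:\varepsilon\in dom(p)\setminus N).$$
For $\zeta\in dom(p)\cap\lambda$, let $a^p_\zeta=a_\zeta$ if $\zeta\in N$, and $a^p_\zeta=u^p_\zeta$ otherwise.

Informally, the next definition says that $p$ can follow the generic $H$ indefinitely without adding points to its stems outside $N$, and without preventing us from putting $e$ into $a_{\xi^*}$.

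**Definition 11:** A. Let $e\subseteq\kappa$ be small. By induction on $\eta$, we say that $p\in\mathbb P_\eta$ is *$e$-solid* if:

a. $u^p_\varepsilon=X_\varepsilon\cap h^p_\varepsilon$ for all $\varepsilon\in dom(p)\cap N$.

b. $a^p_\zeta\cap a^p_\xi\subseteq\gamma$ for all $(\zeta,\xi,\gamma)\in\Pi^p$.

c. If $\xi^*\in dom(p)$, then $e\cap h^p_{\xi^*}=\emptyset$, and $e\cap a^p_\zeta=\emptyset$ whenever $\Pi^p$ contains a triple $(\zeta,\xi^*,\gamma)$ or $(\xi^*,\zeta,\gamma)$.

d. Suppose that $\varepsilon\in(dom(p)\cap N)\setminus\lambda$, $\dot B\in\Phi^p_\varepsilon$, $x\in X_\varepsilon\setminus h^p_\varepsilon$, and $U\subseteq\Lambda$ is small. Then there is an $e$-solid $w\in\mathbb P_\varepsilon$ such that $w\Vdash x\in\dot B$ and $out(w)\restriction U\subseteq out(p)$. We call $w$ a *witness*.

B. A condition is *firm* if there is $Z\in I_N$ such that it is $e$-solid for every $e\in[\kappa\setminus Z]^{\leq\rho^*}$. In particular, a firm condition is $\emptyset$-solid.

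For $\eta\in N$, these notions restricted to $\mathbb P_\eta$ are defined in $V[H_\eta]$. Note also that if $\dot B\in N$ is a nice $\mathbb P_\varepsilon$-name, with $\varepsilon\in N$, and $x\in\dot B[G]$, then some $w\in H_\varepsilon$ forces $x\in\dot B$, and $out(w)=\emptyset$. By induction, it follows that every member of $H$ is $e$-solid for every $e$.

**Claim 12:** Let $\mathcal W\subseteq\mathbb P_\eta$ be a small set of $e$-solid conditions such that $\tau=\bigcup_{p\in\mathcal W}out(p)$ is a function, and let $U\subseteq\Lambda$ be small. Then $\mathcal W$ has an $e$-solid upper bound $q\in\mathbb P_\eta$ with $\tau\subseteq out(q)$ and $out(q)\restriction U\subseteq\tau$.

**Proof:** We build increasing small sets $\mathcal W_n$ of $e$-solid conditions, starting from $\mathcal W_0=\mathcal W$, and increasing ordinals $\sigma_n<\kappa$. Let $\sigma_n$ exceed all the heights occurring in $\mathcal W_n$. Consider the tuples $(p,\varepsilon,\dot B,x)$ as in 11(d) with $p\in\mathcal W_n$ and $x<\sigma_n$. There are fewer than $\kappa$ of them. Treat them one at a time, each time adding a witness for the union of $U$ and the domains of all conditions chosen so far. This gives $\mathcal W_{n+1}$.

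Let $\mathcal W_\omega=\bigcup_n\mathcal W_n$ and $\sigma=\sup_n\sigma_n$. By construction, $\bigcup_{p\in\mathcal W_\omega}out(p)$ is a function whose restriction to $U$ is included in $\tau$.

Define $q$ by taking the unions of the domains, of the sets $\Pi^p$ and of the sets $\Phi^p_\varepsilon$, over $p\in\mathcal W_\omega$. At $\varepsilon\in N$, the stem of $q$ is $(X_\varepsilon\cap\sigma,\sigma)$. At $\varepsilon\notin N$, it consists of the common set $u^p_\varepsilon$ and the supremum of the heights $h^p_\varepsilon$. Then $q\in V$, since no small sequences are added, and $q$ is a condition by 11(b).

We check by induction on $\varepsilon$ that $p\restriction\varepsilon\leq q\restriction\varepsilon$ for all $p\in\mathcal W_\omega$. By 11(a), the stems of $q$ extend those of $p$. Outside $N$ they have no new points. Suppose that $\varepsilon\in N\setminus\lambda$, $\dot B\in\Phi^p_\varepsilon$ and $x\in u^q_\varepsilon\setminus h^p_\varepsilon$. Some $w\in\mathcal W_\omega\cap\mathbb P_\varepsilon$ forces $x\in\dot B$, and $w\leq q\restriction\varepsilon$ by the induction hypothesis.

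Finally, $q$ inherits each clause of Definition 11(A) from the members of $\mathcal W_\omega$. $\square$

**Definition 13:** A. A model $K\prec(H(\Theta),\in)$ in $V$ is *suitable* if $|K|=\kappa$, $K^{<\kappa}\subseteq K$, and $K$ contains the iteration, $N$ and $\xi^*$. Then $V_\kappa\subseteq K$, and $K\cap\kappa^+$ is an ordinal.

B. Let $K$ be suitable, $\eta\in K$, and let $\dot T=(\dot\rho,(\dot A_\alpha:\alpha\in\dot S))\in K$ be a $\mathbb P_\eta$-name of a test. A condition $p\in\mathbb P_\eta$ *anchors $\dot T$ over $K$* if there are

- a cardinal $\rho$ and a set $E\in K$ with $E\subseteq[\kappa]^{\leq\rho}$,
- a small set $c\subseteq\kappa^+\setminus K$, and
- for each $\alpha\in c$, a stem $(t_\alpha,\sigma_\alpha)$ and a set $F_\alpha\subseteq(dom(p)\cap\lambda)\setminus K$,

such that $p$ forces the following:

1. $\dot\rho=\rho$, and every $e\in[\kappa]^{\leq\rho}$ that is free for $(\dot A_\alpha:\alpha\in\dot S)$ belongs to $E$.
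2. For $\alpha\in c$, we have $\alpha\in\dot S$ and $\dot A_\alpha=t_\alpha\cup(\dot a_{F_\alpha}\setminus\sigma_\alpha)$.
3. Every $e\in E$ is disjoint from $\dot A_\alpha$ for some $\alpha\in c$.

**Observation 14:** The conditions that anchor $\dot T$ over $K$ form a dense open subset of $\mathbb P_\eta$.

**Proof:** The set is clearly open. Work in a generic extension containing a given condition. The sets $F(A_\alpha)$ are pairwise disjoint and $|K|=\kappa$. So there is $\beta<\kappa^+$ such that $\alpha\notin K$ and $F(A_\alpha)\cap K=\emptyset$ for all $\alpha\in S\setminus\beta$.

Apply Observation 8, with $d(\alpha,\alpha')$ a strict bound on $A_\alpha\cap A_{\alpha'}$ for $\alpha\neq\alpha'$, to get $\sigma$ and $c\subseteq S\setminus\beta$. Let $E$ be the set of all $e\in[\kappa]^{\leq\rho}$ such that $e\cap\sigma$ is free. Then $E$ is definable from $\kappa$ and members of $V_\kappa$, so $E\in K$. Clause (1) is clear. Clause (3) holds by 8(b), since the sets $A_\alpha\setminus\sigma$ for $\alpha\in c$ are disjoint. The data needed for (2) form a small sequence, so they lie in $V$. Some condition in the generic filter forces all of this and has the sets $F_\alpha$ included in its domain. $\square$

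The next claim replaces an arbitrary test by a test over $N$.

**Claim 15:** (A) implies (B), where:

A. a. $\eta\in N\cap K$, where $K$ is suitable and $\lambda\leq\eta\leq\Lambda$.

b. $\dot b=(\dot b_\alpha:\alpha<\kappa^+)\in V$ is a sequence of nice $\mathbb P_\eta$-names, each belonging to $N$, and $\bar b=\dot b[G]$.

c. $p\in G_\eta$ is firm and anchors $\dot T$ over $K$.

B. There are a test $T'$ of $V[H_\eta]$ and $Z\in I_N$ with the following property. For all $x\in B(\bar b,T')$, all $e'\in[\kappa\setminus Z]^{\leq\rho^*}$ and all small $U\subseteq\Lambda$, there is an $e'$-solid $w\in\mathbb P_\eta$ such that
$$w\Vdash x\in B(\dot b,\dot T)\quad\text{and}\quad out(w)\restriction U\subseteq out(p).$$

**Proof:** Let $\rho$, $E$, $c$ and $(t_\alpha,\sigma_\alpha,F_\alpha)$ be as in Definition 13. Note that $\emptyset\in E$. Let $\gamma^*\cup a_{F^*}\in I_N$ witness that $p$ is firm, and put
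$$\tau=out(p)\restriction K,\qquad Z_0=\gamma^*\cup a_{F^*\cap K}.$$
Both $\tau$ and $F^*\cap K$ belong to $K$.

An *entry* is a tuple $(\alpha,w,t,\sigma,F)$ such that $w\in\mathbb P_\eta$, $(t,\sigma)$ is a stem, $F\subseteq dom(w)\cap\lambda$, and $w$ forces clause (1) of Definition 13 together with
$$\alpha\in\dot S\quad\text{and}\quad\dot A_\alpha=t\cup(\dot a_F\setminus\sigma).$$
The set of entries belongs to $K$. The *visible part* of an entry is
$$C=t\cup\Big(\bigcup_{\zeta\in F}a^w_\zeta\setminus\sigma\Big).$$
Thus $C\in V[H_\eta]$ and $C=^*a_{F\cap N}$.

*Subclaim:* Let $e\in E$, $\beta<\kappa^+$, and let $U\subseteq\Lambda$ have size $\leq\kappa$. Then there are an entry $(\alpha,w,t,\sigma,F)$, with visible part $C$, and a small $F'\subseteq\lambda\cap N$ such that:

1. $\alpha>\beta$ and $C\cap e=\emptyset$.
2. $(F\cup F')\cap U=\emptyset$ and $out(w)\restriction U\subseteq\tau$.
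3. $w$ is $e'$-solid for every $e'\in[\kappa\setminus(Z_0\cup a_{F'})]^{\leq\rho^*}$.

*Proof:* All the parameters are in $K[G]$, which is an elementary submodel of $H(\Theta)^{V[G]}$. So if there is a counterexample $(e,\beta,U)$, there is one in $K[G]$. By the chain condition, $K[G]$ and $K$ have the same ordinals. Hence $\beta\in K$ and $U\subseteq K$.

As $p\in G$, there is $\alpha\in c$ with $\dot A_\alpha[G]\cap e=\emptyset$. The visible part of the entry $(\alpha,p,t_\alpha,\sigma_\alpha,F_\alpha)$ is included in $\dot A_\alpha[G]$. This entry and $F'=F^*\setminus K$ satisfy (1)–(3), a contradiction. This proves the subclaim.

*The choice of $T'$ and $Z$.* From now on we work in $V[H_\eta]$, where the subclaim also holds. List $E$ as $(e_i:i<\kappa^+)$, with each member appearing unboundedly often. Choose by induction entries $(\alpha_i,w_i,t_i,\sigma_i,F_i)$, with visible parts $C_i$, and sets $F'_i$. At step $i$, apply the subclaim to $e_i$, to $\sup_{j<i}\alpha_j$, and to
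$$\{\xi^*\}\cup dom(\tau)\cup\bigcup_{j<i}(dom(w_j)\cup F'_j).$$
Then:

- The $\alpha_i$ are strictly increasing.
- The sets $F_i\cup F'_i$ are pairwise disjoint and do not contain $\xi^*$.
- Each $out(w_i)$ is compatible with $\tau$, and the sets $dom(out(w_i))\setminus dom(\tau)$ are pairwise disjoint.
- Every $e\in E$ is free for $(C_i:i<\kappa^+)$.

Let $\rho'=\max(\rho,\rho^*)$. The sets $C_i\cup a_{F'_i}$ are pairwise almost disjoint. Apply Observation 8 to $(C_i:i<\kappa^+)$ and $\rho'$, with $d$ strictly bounding the pairwise intersections of the sets $C_i\cup a_{F'_i}$. Call the resulting ordinal $\gamma$, and let
$$A'_i=C_i\cup(a_{F'_i}\setminus\gamma).$$
We claim:

$(*)$ If $e\in E$ and $e'\in[\kappa\setminus\gamma]^{\leq\rho^*}$, then $e\cup e'$ is free for $(A'_i:i<\kappa^+)$.

Indeed, $(e\cup e')\cap\gamma=e\cap\gamma$ is free for $(C_i:i<\kappa^+)$. So in every final segment of $\kappa^+$ there are more than $\rho'$ indices $i$ such that $C_i$ misses $e\cap\gamma$ and the sets $A'_i\setminus\gamma$ are pairwise disjoint. For one of these indices, $A'_i$ misses $e\cup e'$.

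For $x<\kappa$ and $y\in[\kappa]^{\leq\rho'}$, consider the set $\{i:x\in b_{\alpha_i},\ A'_i\cap y=\emptyset\}$. There are only $\kappa$ such sets, so some $i_0<\kappa^+$ is above all those that are bounded. Let $T'$ be the test with parameter $\rho'$ that has $A'_i$ at the index $\alpha_i$, for $i\geq i_0$. Let $Z=Z_0\cup\gamma$.

*The construction of $w$.* Let $x$, $e'$ and $U$ be as in (B). Let $L$ be the set of all $i<\kappa^+$ such that
$$x\in b_{\alpha_i},\qquad a_{F'_i}\cap e'=\emptyset,\qquad dom(out(w_i))\cap U\subseteq dom(\tau).$$
For $i\in L$, the condition $w_i$ is $e'$-solid, by clause (3) of the subclaim.

Let $e\in E$. By $(*)$, the definition of $B(\bar b,T')$ and the choice of $i_0$, there are unboundedly many $i$ such that $x\in b_{\alpha_i}$ and $A'_i\cap(e\cup e')=\emptyset$. All but a small number of them belong to $L$. Hence $L$ is unbounded, and every $e\in E$ is free for $(C_i:i\in L)$.

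The sets $D_i=\bigcup_{\zeta\in F_i}a^{w_i}_\zeta$ are pairwise almost disjoint. By Observation 8 there are $\sigma<\kappa$ and a small $L'\subseteq L$ such that:

- $\sigma_i\leq\sigma$ and $D_i\cap D_j\subseteq\sigma$ for $i\neq j$ in $L'$.
- For every $e\in E$, the set $e\cap\sigma$ is disjoint from $C_i$ for more than $\rho$ many $i\in L'$.

Choose $r\in H_\eta$ that forces $x\in\dot b_{\alpha_i}$ for all $i\in L'$, and that has a stem of height $\geq\sigma$ at each $\zeta\in F_i\cap N$, for $i\in L'$. By Claim 12, the set $\{w_i:i\in L'\}\cup\{r\}$ has an $e'$-solid upper bound $w'$ with $out(w')\restriction U\subseteq\tau$. Moreover, $a^{w'}_\zeta=a^{w_i}_\zeta$ for $\zeta\in F_i$ and $i\in L'$.

Obtain $w$ from $w'$ by two changes. First, raise the heights at all $\zeta\in F_i\setminus N$, for $i\in L'$, to at least $\sigma$. Second, add the triples $(\zeta,\zeta',\sigma)$ for all $\zeta\in F_i$ and $\zeta'\in F_j$, where $i\neq j$ are in $L'$. Since $D_i\cap D_j\subseteq\sigma$, this is a condition, and it satisfies 11(b). The trunk is unchanged and $\xi^*$ is not involved, so $w$ is $e'$-solid.

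Now $w$ forces that $\dot A_{\alpha_i}\cap\sigma=C_i\cap\sigma$ for $i\in L'$, and that the sets $\dot A_{\alpha_i}\setminus\sigma$ for $i\in L'$ are pairwise disjoint. It therefore forces that every $e\in E$ is disjoint from $\dot A_{\alpha_i}$ for some $i\in L'$. It also forces that $E$ contains all free sets of size $\leq\dot\rho$, and that $\alpha_i\in\dot S$ and $x\in\dot b_{\alpha_i}$ for $i\in L'$. Thus $w\Vdash x\in B(\dot b,\dot T)$. $\square$

**Claim 16:** For every $p\in\mathbb P$ there is $q\geq p$ that forces "$q$ is firm". Hence every member of $G$ has a firm extension in $G$.

**Proof:** Let $p_0=p$. Given $p_n$, choose a suitable $K_n$ with $p_n\in K_n$. For each Luzin $\varepsilon\in dom(p_n)\cap N$ and each $\dot B\in\Phi^{p_n}_\varepsilon$, choose in $K_n$ a $\mathbb P_\varepsilon$-name $\dot T$ of a test such that $B(\dot b^\varepsilon,\dot T)\subseteq\dot B$ is forced. By Observations 4 and 14, there is $p_{n+1}\geq p_n$ such that $p_{n+1}\restriction\varepsilon$ anchors $\dot T$ over $K_n$ for all these $\varepsilon$ and $\dot T$. Let $p_\omega$ be the union of the $p_n$.

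Let $\varepsilon\in dom(p_\omega)\cap N$ be Luzin and let $\dot B\in\Phi^{p_\omega}_\varepsilon$. In $V[H_\varepsilon]$, call a set $Y\subseteq\kappa$ a *shadow* of $\dot B$ if there is $Z\in I_N$ with the following property. For all $x\in Y$, all $e\in[\kappa\setminus Z]^{\leq\rho^*}$ and all small $U$, some $e$-solid $w\in\mathbb P_\varepsilon$ forces $x\in\dot B$ and satisfies $out(w)\restriction U\subseteq out(p_\omega)$.

Let $\dot B^+$ be a nice $(\mathbb P_\varepsilon\cap N)$-name for the following set. If $\dot B$ has a shadow of the form $B(\bar b^\varepsilon,T')$ with $T'$ a test of $V[H_\varepsilon]$, then $\dot B^+$ names such a shadow. Otherwise it names $\kappa$. In either case the set is thick in $V[G_\varepsilon]$. So $\dot B^+\in\mathcal B_\varepsilon\cap N$, by 10(c).

Let $q$ be obtained from $p_\omega$ by adding each $\dot B^+$ to $\Phi_\varepsilon$. Then $q\geq p$ and $out(q)=out(p_\omega)$.

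Suppose that $q\in G$. We prove by induction on $\eta\in[\lambda,\Lambda]$ that $q\restriction\eta$ is firm. Clauses 11(a) and 11(b) hold since $q\in G$. Clause 11(c) holds for all $e$ that are disjoint from a certain member of $I_N$. Since $I_N$ is closed under small unions, it suffices to treat 11(d) for one pair $(\varepsilon,\dot B)$ with $\varepsilon<\eta$.

*Case I: $\dot B\in N$.* By 4(e), every $x\in X_\varepsilon\setminus h^q_\varepsilon$ is in $\dot B[G]$. So it has a witness in $H_\varepsilon$, which works for all $e$ and $U$.

*Case II: $\dot B\notin N$.* Then $\varepsilon$ is Luzin, by 10(b), and $\dot B\in\Phi^{p_n}_\varepsilon$ for some $n$. The condition $q\restriction\varepsilon\in G_\varepsilon$ anchors the corresponding $\dot T$ over $K_n$, and it is firm by the induction hypothesis. Claim 15 shows that $\dot B$ has a shadow of the required form. Hence $\dot B^+[G]$ is a shadow of $\dot B$. By 4(e) it includes $X_\varepsilon\setminus h^q_\varepsilon$. This gives 11(d) for all $e$ of size $\leq\rho^*$ that are disjoint from a certain member of $I_N$. $\square$

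**Claim 17:** Let $N$ be good and $\xi\in\lambda\setminus N$.

a. No function in $V[H]$ eventually dominates the function $f_\xi(\beta)=\min(a_\xi\setminus\beta)$.

b. Suppose that $\rho<\kappa$, $E\in V[H]$, $E\subseteq[\kappa]^{\leq\rho}$, and every $Z\in I_N$ is disjoint from some member of $E$. Then $a_\xi$ includes a member of $E$.

c. In $V[G]$, $\mathfrak b_\kappa=\mu$ and $\{a_\zeta:\zeta<\lambda\}$ is $\kappa$-mad.

**Proof:** We use the preceding claims with $\xi^*=\xi$, and with $\rho^*\geq\rho$ in (b).

a. Let $\dot g$ be a $(\mathbb P\cap N)$-name. Suppose that some $q\in G$ forces $\dot f_\xi(\beta)\leq\dot g(\beta)$ for all $\beta\geq\gamma$. We may assume that $\xi\in dom(q)$ and that $q$ is firm. Fix $\beta\geq\max(\gamma,h^q_\xi)$, and let $r\in H$ force $\dot g(\beta)=\delta$. By Claim 12, $q$ and $r$ have an upper bound $q'$ with $u^{q'}_\xi=u^q_\xi$. Raising the height at $\xi$ above $\delta$ forces $\dot f_\xi(\beta)>\delta$, a contradiction.

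b. Let $\dot E$ be a $(\mathbb P\cap N)$-name of $E$. Suppose that some $q\in G$ forces that $\dot a_\xi$ includes no member of $\dot E$. We may assume that $\xi\in dom(q)$ and that $q$ is firm, as witnessed by $Z$. Choose $e\in E$ disjoint from $Z$, and choose $r\in H$ forcing $e\in\dot E$. By Claim 12, $q$ and $r$ have an $e$-solid upper bound $q'$. By 11(c), we can extend $q'$ by adding $e$ to its stem at $\xi$. This is a contradiction.

c. Every $g\in\kappa^\kappa$ belongs to $V[H]$ for some good $N$, and $\mu\not\subseteq N$. So $\{f_\xi:\xi<\mu\}$ is unbounded by (a). Together with 7(b), this gives $\mathfrak b_\kappa=\mu$.

Suppose that $X\in[\kappa]^\kappa$ is almost disjoint from every $a_\zeta$. Take a good $N$ with $X\in V[H]$, and take $\xi\in\lambda\setminus N$. For each $\gamma<\kappa$, clause (b) applies to $\{\{x\}:x\in X\setminus\gamma\}$. So $a_\xi\cap X$ is unbounded, a contradiction. $\square$

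It remains to find Luzin sequences. In $V[G]$, let $\mathcal A$ be a $\kappa$-mad family of size $<\lambda$. By 2(a) and 4(c), there is a nonprincipal $\kappa$-complete ultrafilter $D$ on $\kappa$ in $V[G]$. Following [HwSh1], choose distinct $A^*_i\in\mathcal A$ for $i<\kappa$, and let $\pi(i,\alpha)$ be the $\alpha$th element of $A^*_i\setminus\bigcup_{j<i}A^*_j$. Put
$$W=\{Y\subseteq\kappa:\{i:\{\alpha:\pi(i,\alpha)\in Y\}\in D\}\in D\}.$$
This is a nonprincipal $\kappa$-complete ultrafilter. Each member of $\mathcal A$ is almost disjoint from all but at most one of the $A^*_i$, so $W\cap\mathcal A=\emptyset$.

We divide the functions $g:\kappa\to\kappa$ into three classes:

- $g$ is *constant* if it takes a single value on a set in $W$.
- $g$ is *caught* if it is not constant and $g^{-1}(a_\zeta)\in W$ for some $\zeta<\lambda$. This $\zeta$ is unique, and we denote it by $\zeta(g)$.
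- $g$ is *wild* otherwise.

For $A\in\mathcal J$, the $\kappa$-completeness of $W$ gives the following. A constant $g$ has $g^{-1}(A)\in W$ iff its value is in $A$. A caught $g$ has $g^{-1}(A)\in W$ iff $\zeta(g)\in F(A)$. A wild $g$ never has $g^{-1}(A)\in W$.

The next claim is the only place where we use $|\mathcal A|<\lambda$, as opposed to $|\mathcal A|<\chi$.

**Claim 18:** In $V[G]$, let $\mathcal X$ be a set of fewer than $\mu$ subsets of $\kappa$ and functions from $\kappa$ to $\kappa$. Then there is $b\in\mathcal A$ such that (A) implies (B), where:

A. $Y\in\mathcal X\cap W$, $A\in\mathcal J$, $(g_i:i<\theta)$ is a small sequence of functions from $\mathcal X$, and $g_i^{-1}(A)\notin W$ for all $i<\theta$.

B. There is $x\in b\cap Y$ such that $g_i(x)\notin A$ for all $i<\theta$.

**Proof:** Let $\mathcal Y\subseteq W$ consist of the following sets:

- the members of $\mathcal X\cap W$;
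- for each constant $g\in\mathcal X$, the fiber of $g$ that belongs to $W$;
- for each non-constant $g\in\mathcal X$ and each $\gamma<\kappa$, the set $g^{-1}(\kappa\setminus\gamma)$;
- for each caught $g\in\mathcal X$, the set $g^{-1}(a_{\zeta(g)})$.

Take a good $N$ with $\mathcal X\cup\mathcal Y\subseteq V[H]$. For $\xi\in\lambda\setminus N$, let
$$\mathcal Y_\xi=\mathcal Y\cup\{g^{-1}(a_\xi):g\in\mathcal X\text{ is wild}\}.$$

This family has the intersection property. To see it, let $Y'$ be the intersection of a small part of $\mathcal Y$ with a final segment of $\kappa$, and let $(g_i:i<\rho)$ be a small sequence of wild members of $\mathcal X$. The set
$$E=\{\{g_i(x):i<\rho\}:x\in Y'\}$$
belongs to $V[H]$. For $Z\in I_N$, we have $Y'\setminus\bigcup_{i<\rho}g_i^{-1}(Z)\in W$, so some member of $E$ is disjoint from $Z$. By 17(b), there is $x\in Y'$ with $g_i(x)\in a_\xi$ for all $i<\rho$.

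By 7(b), $\mathcal Y_\xi$ has a pseudo-intersection $Y_\xi$. Some member of $\mathcal A$ meets $Y_\xi$ in an unbounded set. Since $|\lambda\setminus N|=\lambda>|\mathcal A|\cdot\kappa$, a single $b\in\mathcal A$ does so for at least $\kappa$ many $\xi$.

Now assume (A), and choose such a $\xi$ outside $F(A)$. Every large enough $x\in b\cap Y_\xi$ satisfies (B). Indeed, $x\in Y$. If $g_i$ is constant, then $g_i(x)$ is its value on the fiber in $W$, and this value is not in $A$. If $g_i$ is caught, then $\zeta(g_i)\notin F(A)$, and $g_i(x)$ is an element of $a_{\zeta(g_i)}$ above the bounded set $a_{\zeta(g_i)}\cap A$. If $g_i$ is wild, the same argument applies with $\xi$ in place of $\zeta(g_i)$. $\square$

**Claim 19:** In $V[G]$, every $\kappa$-mad family $\mathcal A$ of size $<\lambda$ contains a Luzin sequence of distinct sets.

**Proof:** Fix names for $\mathcal A$ and $W$, and a condition in $G$ that forces them to be as above. In $V$, choose by induction on $\alpha<\kappa^+$ increasing good models $N_\alpha$ and nice names $\dot b_\alpha\in N_{\alpha+1}$. We require the fixed condition to force that $\dot b_\alpha$ satisfies Claim 18 for the set $\mathcal X_\alpha$ of all subsets of $\kappa$ and functions from $\kappa$ to $\kappa$ that have names in $N_\alpha$.

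Let $N=\bigcup_\alpha N_\alpha$, which is good, and let $\bar b=(\dot b_\alpha[G]:\alpha<\kappa^+)$. Then $\bar b\in V[H]$. If $\beta<\alpha$, then $\kappa\setminus b_\beta\in\mathcal X_\alpha\cap W$, so $b_\alpha$ meets this set. Hence the $b_\alpha$ are distinct.

*Subclaim:* If $T=(\rho,(A_\alpha:\alpha\in S))$ is a test of $V[H]$, then $B(\bar b,T)\in W$.

*Proof:* Suppose not. In $V[H]$, choose for each $x\notin B(\bar b,T)$ a free set $e(x)\in[\kappa]^{\leq\rho}$ that meets $A_\alpha$ whenever $\alpha\in S$ and $x\in b_\alpha$. For some $\theta<\kappa$, the set $Y$ of those $x$ for which $e(x)$ has order type $\theta$ is in $W$. For $i<\theta$, let $g_i(x)$ be the $i$th element of $e(x)$ if $x\in Y$, and $0$ otherwise. The set $Y$ and the functions $g_i$ are in $V[H]$. By 10(c), they all belong to $\mathcal X_\beta$ for some $\beta<\kappa^+$.

Let $e_0$ be the set of the values taken, on sets in $W$, by the constant functions among the $g_i$. Then $e_0\subseteq e(x)$ for some $x$, so $e_0$ is free. The sets $F(A_\alpha)$ are pairwise disjoint. We can therefore choose $\alpha\in S\setminus\beta$ such that $A_\alpha\cap e_0=\emptyset$ and $\zeta(g_i)\notin F(A_\alpha)$ for every caught $g_i$.

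Now $g_i^{-1}(A_\alpha)\notin W$ for all $i<\theta$. By the choice of $b_\alpha$, there is $x\in b_\alpha\cap Y$ with $e(x)\cap A_\alpha=\emptyset$. This contradicts the choice of $e(x)$, and proves the subclaim.

Suppose now that $\bar b$ is not Luzin in $V[G]$. Then there are $\theta,\gamma<\kappa$, names $\dot T_k$ of tests for $k<\theta$, and $q\in G$ such that
$$q\Vdash\bigcap_{k<\theta}B(\dot b,\dot T_k)\subseteq\gamma.$$
Fix any $\xi^*\in\lambda\setminus N$, let $\rho^*=\aleph_0$, and take a suitable $K$ that contains all the $\dot T_k$. By Observation 14 and Claim 16, we may assume that $q$ anchors every $\dot T_k$ over $K$ and is firm.

Let $T'_k$ be the test given by Claim 15 for $\dot T_k$, with $\eta=\Lambda$. By the subclaim there is $x\geq\gamma$ that belongs to every $B(\bar b,T'_k)$. By induction on $k<\theta$, use Claim 15 to choose $\emptyset$-solid conditions $w_k$ such that $w_k\Vdash x\in B(\dot b,\dot T_k)$ and
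$$out(w_k)\restriction\Big(dom(q)\cup\bigcup_{j<k}dom(w_j)\Big)\subseteq out(q).$$
By Claim 12, the set $\{q\}\cup\{w_k:k<\theta\}$ has an upper bound. It forces $x\in\bigcap_{k<\theta}B(\dot b,\dot T_k)$, contradicting the choice of $q$. $\square$

**Theorem 20:** Under Hypothesis 2, there is a $(<\kappa)$-directed closed $\kappa^+$-c.c. forcing notion that forces
$$\mathfrak b_\kappa=\mu,\qquad\mathfrak a_\kappa=\lambda,\qquad\mathfrak d_\kappa=2^\kappa=\chi.$$

**Proof:** We use $\mathbb P$, which has the stated closure and chain condition by 4(c). Observation 7(a) gives $\mathfrak d_\kappa=2^\kappa=\chi$. Claim 17(c) gives $\mathfrak b_\kappa=\mu$ and a $\kappa$-mad family of size $\lambda$. A $\kappa$-mad family of size $<\lambda$ would contain a Luzin sequence of distinct sets, by Claim 19. This contradicts 7(c). Hence $\mathfrak a_\kappa=\lambda$. $\square$

The assumptions of the main result imply Hypothesis 2. The forcing preserves cofinalities, and it preserves the supercompactness of $\kappa$ by indestructibility. The assumptions themselves can be arranged over any model of GCH in which $\kappa$ is supercompact. By Laver's theorem ([La]), there is a $\kappa$-c.c. forcing of size $\kappa$ after which $\kappa$ is supercompact and remains so in every $(<\kappa)$-directed closed extension. Such a forcing preserves GCH from $\kappa$ on.

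## Open problems

In our models $\mathfrak d_\kappa=2^\kappa$, so we have not obtained the higher analog of the inequality $\mathfrak d<\mathfrak a$ from [Sh2].

**Question 1:** Is $\mathfrak d_\kappa<\mathfrak a_\kappa$ consistent for a measurable cardinal $\kappa$?

The proof of Claim 19 depends on a $\kappa$-complete ultrafilter in the final model.

**Question 2:** a. Can $\mathfrak a_{\aleph_1}$ be singular?

b. Are large cardinals needed to make $\mathfrak a_\kappa$ singular for some regular uncountable $\kappa$?

The restriction on $\mu$ comes from the need for models of size $<\mu$ that are closed under $\kappa$-sequences.

**Question 3:** Does the main result hold when $\mu>\kappa^+$ is the successor of a cardinal of cofinality $\leq\kappa$?

The last question returns to the subject of [HwSh1].

**Question 4:** Is it consistent that $\kappa$ is supercompact, $\mathfrak a_\kappa$ is singular, and some $\kappa$-mad family of size $\mathfrak a_\kappa$ is $\Sigma^1_1(\kappa)$?
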